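\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amssymb,enumerate}
\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\DD}{{\mathbb{D}}}
\newcommand{\FF}{{\mathbb{F}}}
\newcommand{\QQ}{{\mathbb{Q}}}
\newcommand{\RR}{{\mathbb{R}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\fA}{{\mathfrak{A}}}
\newcommand{\fS}{{\mathfrak{S}}}
\newcommand{\fp}{{\mathfrak{p}}}
\newcommand{\bB}{{\mathbf{B}}}
\newcommand{\bG}{{\mathbf{G}}}
\newcommand{\bH}{{\mathbf{H}}}
\newcommand{\bL}{{\mathbf{L}}}
\newcommand{\bM}{{\mathbf{M}}}
\newcommand{\bS}{{\mathbf{S}}}
\newcommand{\bT}{{\mathbf{T}}}
\newcommand{\bU}{{\mathbf{U}}}
\newcommand{\bV}{{\mathbf{V}}}
\newcommand{\cA}{{\mathcal{A}}}
\newcommand{\cD}{{\mathcal{D}}}
\newcommand{\cE}{{\mathcal{E}}}
\newcommand{\cF}{{\mathcal{F}}}
\newcommand{\cG}{{\mathcal{G}}}
\newcommand{\cH}{{\mathcal{H}}}
\newcommand{\cK}{{\mathcal{K}}}
\newcommand{\cO}{{\mathcal{O}}}
\newcommand{\cP}{{\mathcal{P}}}
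\newcommand{\cQ}{{\mathcal{Q}}}
\newcommand{\cR}{{\mathcal{R}}}
\newcommand{\cS}{{\mathcal{S}}}
\newcommand{\cY}{{\mathcal{Y}}}
\newcommand{\sH}{{\mathsf{H}}}
\newcommand{\Aut}{{\operatorname{Aut}}}
\newcommand{\Out}{{\operatorname{Out}}}
\newcommand{\Br}{{\operatorname{Br}}}
\newcommand{\Cl}{{\operatorname{Cl}}}
\newcommand{\End}{{\operatorname{End}}}
\newcommand{\Gal}{{\operatorname{Gal}}}
\newcommand{\Hom}{{\operatorname{Hom}}}
\newcommand{\RHom}{{\operatorname{RHom}}}
\newcommand{\Ind}{{\operatorname{Ind}}}
\newcommand{\Irr}{{\operatorname{Irr}}}
\newcommand{\pr}{{\operatorname{pr}}}
\newcommand{\sgn}{{\operatorname{sgn}}}
\newcommand{\RG}{{\mathrm{R}\Gamma}}
\newcommand{\GG}{{\mathrm{G}\Gamma}}
\newcommand{\tX}{{\tilde X}}
\newcommand{\tN}{{\tilde N}}
\newcommand{\tB}{{\tilde B}}
\let\la=\lambda
\let\vhi=\varphi

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
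\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{Braid group actions and\\ the McKay--Navarro conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove Navarro's Galois refinement of the McKay conjecture for all finite
groups and all primes $\ell\ge17$. For $5\le\ell\le13$ we verify the inductive
condition of Navarro, Sp\"ath and Vallejo for all but finitely many simple
groups. The main case is that of groups of Lie type in characteristic other
than $\ell$. There the bijection comes from the action of a braid group on
the cohomology of a Deligne--Lusztig variety, and the construction is the same
in all types.
\end{abstract}

\maketitle

\section{Main results} \label{sec:main}

Let $\ell$ be a prime, and let $\cH$ be the group of those automorphisms of
$\QQ^{\rm ab}$ which act on the roots of unity of order prime to $\ell$ by
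$\xi\mapsto\xi^{\ell^j}$ for some integer $j$. Write $\Irr_{\ell'}(G)$ for the
set of irreducible characters of degree prime to $\ell$ of a finite group $G$.
In 2004 Navarro \cite{Na} proposed the following refinement of the McKay
conjecture:
\begin{itemize}
\item[(MNC)] If $R$ is a Sylow $\ell$-subgroup of a finite group $G$, then
 there is an $\cH$-equivariant bijection
 $\Irr_{\ell'}(G)\to\Irr_{\ell'}(N_G(R))$.
\end{itemize}
Thus the fields of values over $\QQ_\ell$ of these characters should be
determined locally. Our principal result is:

\begin{thm}   \label{thm:main}
 The McKay--Navarro conjecture {\rm(MNC)} holds for all finite groups and all
 primes $\ell\ge17$.
\end{thm}

The proof uses the reduction theorem of Navarro, Sp\"ath and Vallejo
\cite[Thm.~A]{NSV}: (MNC) holds for $G$ if every non-abelian simple group of
order divisible by $\ell$ involved in $G$ satisfies the \emph{inductive
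condition}, which we recall in Definition~\ref{def:ind}.

The McKay conjecture itself was proved by Cabanes and Sp\"ath \cite{CS}.
Ruhstorfer and Schaeffer Fry \cite{RS} proved (MNC) for $\ell=2$. To our
knowledge it was open for every odd prime. The inductive condition is known for
groups of Lie type in their defining characteristic, by Ruhstorfer \cite{Ru}
and Johansson \cite{Jo1}, and for the Suzuki and Ree groups, by Johansson
\cite{Jo2}. For the other groups of Lie type, Ruhstorfer, Schaeffer Fry,
Sp\"ath and Taylor \cite{RSST} obtained partial results, on unipotent characters
and on type $A$. Brunat and Nath \cite{BN} proved (MNC) for the alternating
groups. We show:

\begin{thm}[The Inductive Condition]   \label{thm:ind}
 Let $\ell\ge5$ and let $S$ be a non-abelian simple group of order divisible by
 $\ell$. Then $S$ satisfies the inductive condition at $\ell$, except possibly
 when $\ell^2$ divides $|S|$ and $S$ is a sporadic group, the Tits group, or a
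 group of Lie type with exceptional Schur multiplier.
\end{thm}

The exceptions are finite in number and occur only for $\ell\le13$. We do not
treat them, nor the prime~$3$, nor the blockwise form of (MNC).

The main step is the following. In the rest of this introduction $\bG$ is a
simple simply connected algebraic group with a Frobenius endomorphism $F$
defining an $\FF_q$-structure, such that $\bG^F$ is quasi-simple. Further,
$\ell\ge5$ divides $|\bG^F|$ but not $q$, and $e$ is the order of $q$ modulo
$\ell$. We let $\bS$ be a Sylow $e$-torus of $\bG$ and put $\bL=C_\bG(\bS)$ and
$N=N_\bG(\bS)^F$.

\begin{thm}[Groups of Lie Type]   \label{thm:Lie}
 The pair $(\bG^F,N)$ satisfies the inductive condition at $\ell$.
 Corresponding characters $\chi$ and $\vhi$ satisfy
 $\chi(1)\equiv\pm\vhi(1)\pmod\ell$.
\end{thm}

Malle's McKay bijections \cite{Ma07} for this pair rest on the
$e$-Harish-Chandra theory of Brou\'e, Malle and Michel \cite{BMM}. Kessar and
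Malle \cite[Thm.~1.4]{KM} extended that theory to quasi-isolated series in
their work on Brauer's height zero conjecture. Its isometries are obtained by
decomposing Lusztig induction explicitly, and it is hard to follow Galois
automorphisms and extensions of characters through them. For Sylow tori we
replace the isometries by an algebra which acts on cohomology and is defined
over $\ZZ_\ell$.

\begin{thm}[Endomorphism Algebras]   \label{thm:End}
 There is a Deligne--Lusztig variety $Y$ for $\bL$ with the following
 properties. Put $C=\RG_c(Y,\ZZ_\ell)$, and take morphisms in the derived
 category of $\ZZ_\ell\bG^F$.
 \begin{enumerate}[\rm(a)]
  \item $\Hom(C,C[i])=0$ for all $i\ne0$.
  \item The action of $\bL^F$ on $C$ extends to an action of a group $B$, an
   extension of $N$ by a pure braid group. Any set of representatives in $B$
   for $N/\bL^F$ is a basis of $\End(C)$ over $\ZZ_\ell\bL^F$.
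 \end{enumerate}
\end{thm}

Statements of this kind were conjectured by Brou\'e, Malle and Michel, see
\cite{BMa93,BMi}, and the braid group actions are due to Brou\'e--Michel and
Digne--Michel \cite{BMi,DM14}. The disjointness of the cohomology groups for
roots of the full twist is the subject of recent work of Eteve \cite{Ete26}.
We need an integral statement for all characters of $\bL^F$, and we give an
independent proof.

That proof compares $F$ with $F^n$ for large powers $n$ of $\ell$. By Smith
theory, the cohomology of the endomorphism complex can only grow with $n$. On
the other hand, the centrality of the full twist allows us to estimate it with
an error that does not depend on $n$. The use of Smith theory for base change
goes back to Treumann and Venkatesh \cite{TV}; Cotner \cite{Co1,Co2} has applied
base change and Tate cohomology to Lusztig induction. To deduce
Theorem~\ref{thm:Lie} we deform representations of $N$ into representations of
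$B$ by the monodromy construction of Brou\'e, Malle and Rouquier \cite{BMR}.

Section~\ref{sec:back} contains the inductive condition and the geometric
background. We prove Theorem~\ref{thm:End} in Section~\ref{sec:End} and
Theorem~\ref{thm:Lie} in Section~\ref{sec:Lie}. Section~\ref{sec:proof} deals
with the remaining simple groups and completes the proofs of
Theorems~\ref{thm:main} and~\ref{thm:ind}.

\section{Background results and methods} \label{sec:back}

From now on $\ell\ge5$. We put $K=\QQ_\ell$, $\cG=\Gal(\bar K/K)$ and
$k=\bar\FF_\ell$. Ordinary characters take values in $\bar K$. The groups $\cH$
and $\cG$ induce the same automorphisms on every cyclotomic number field, so we
may work with $\cG$.

\subsection{The inductive condition}   \label{subsec:ind}
Let $X$ be quasi-simple with Sylow $\ell$-subgroup $R\ne1$, let
$\Gamma=\Aut(X)_R$, and let $N$ be a $\Gamma$-stable subgroup with
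$N_X(R)\le N<X$. Put $\tX=X\rtimes\Gamma$ and $\tN=N\rtimes\Gamma$. Note that
$C_\tX(X)\le\tN$.

Let $\cP$ be a projective representation of $\tX_\chi$ associated with
$\chi\in\Irr(X)$. If $a\in\tN\times\cG$ fixes $\chi$, then $\cP^a$ is similar
to $\mu_a\cP$ for a unique function $\mu_a$ on $\tX_\chi/X$ with $\mu_a(1)=1$.

\begin{defn}[{\cite[Defs.~1.5 and~3.1]{NSV}}]   \label{def:ind}
 The pair $(X,N)$ satisfies the \emph{inductive condition} if there is a
 $\Gamma\times\cG$-equivariant bijection
 $\Irr_{\ell'}(N)\to\Irr_{\ell'}(X)$ such that for corresponding $\vhi$ and
 $\chi$ there are associated projective representations $\cP'$ of $\tN_\vhi$
 and $\cP$ of $\tX_\chi$ with the following properties:
 \begin{enumerate}[\rm(1)]
  \item their factor sets have roots of unity as values, and agree on
   $\tN_\vhi$;
  \item each element of $C_\tX(X)$ acts by the same scalar in $\cP$ and $\cP'$;
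  \item for all $a\in(\tN\times\cG)_\vhi$, the functions $\mu_a$ and $\mu_a'$
   attached to $\cP$ and $\cP'$ agree on $\tN_\vhi$.
 \end{enumerate}
 A simple group satisfies the inductive condition if its universal covering
 group $X$ does so for some $N$.
\end{defn}

By (1) and Brauer's theorem, $\cP$ and $\cP'$ can be realised over
$\QQ^{\rm ab}$, as is required in \cite{NSV}. By the butterfly theorem
\cite[\S2]{NSV} one may replace $\tX$ by any overgroup inducing all
automorphisms of $X$.

We shall obtain $\cP$ from $\cP'$ as follows. Let $\tB\to\tN$,
$b\mapsto\bar b$, be a surjective homomorphism with a given splitting over
$C_\tX(X)$, and let $B$ be the preimage of $N$. The kernel of
$X\rtimes\tB\to\tX$, $(x,b)\mapsto x\bar b$, consists of the elements
$(\bar b^{-1},b)$ with $b\in B$. It commutes with $X$, and we identify it with
$B$. Let $M$ be a finite-dimensional $K[X\rtimes\tB]$-module on which
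$C_\tX(X)\le\tB$ acts trivially. Then $M$ is an $(X,B)$-bimodule, and for a
representation $\rho$ of $B$ over $\bar K$ we put
$$\Psi(\rho)=M\otimes_{KB}\rho.$$
Suppose that $\rho$ extends to a projective representation $\tilde\rho$ of a
group $B\le B'\le\tB$ whose factor set is inflated from $B'/B$. The diagonal
action on $M\otimes\tilde\rho$ makes $\Psi(\rho)$ into a projective
representation $\Psi(\tilde\rho)$ of $X\bar B'$. It has the same factor set as
$\tilde\rho$ and the same scalars on $C_\tX(X)$. Moreover, $\Psi$ commutes with
$\tB\times\cG$ and with multiplication by functions on $B'/B$.

\subsection{Sylow tori}   \label{subsec:sylow}
Let $\bG$ be connected reductive with a Frobenius endomorphism $F$ over $\FF_q$,
where $\ell\nmid q$. Define $e$, $\bS$, $\bL$ and $N$ as in the introduction,
and put
$$X=\bG^F,\qquad W=N/\bL^F,\qquad Z=\bS_\ell^F.$$
On the cocharacters of an $F$-stable torus, $F$ acts as $q\phi$ with $\phi$ of
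finite order. Let $\zeta=\exp(2\pi i/e)$ and let $V$ be the $\zeta$-eigenspace
of $\phi$ in $X_*(\bS)\otimes\CC$. It is defined over $\QQ(\zeta)$, and its
Galois conjugates span $X_*(\bS)\otimes\CC$. The group $W$ acts faithfully on
$V$ as a reflection group, and it is trivial only if $\bS$ is central
\cite{BMa92,LS}. The roots of $\bG$ outside $\bL$ restrict to non-zero linear
forms on $V$. Let $\cA$ be the set of their kernels and $V^\circ$ the complement
of the union of these hyperplanes. Then $W$ acts freely on $V^\circ$.

As $e$ divides $\ell-1$, the lattice $X_*(\bS)\otimes\ZZ_\ell$ is a direct sum
of eigenlattices of $F$. Let $\Xi$ be the one whose eigenvalue $u$ is congruent
to $1$ modulo $\ell$. We consider the hypothesis
\begin{equation}\tag{$*$}
 \bL^F/Z\text{ is an $\ell'$-group.}
\end{equation}
In Sections~\ref{sec:back} and~\ref{sec:End}, the letter $n$ denotes a power of
$\ell$. We write $X_n=\bG^{F^n}$, $L_n=\bL^{F^n}$ and $Z_n=\bS_\ell^{F^n}$. The
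Lang covering of $\bS$ identifies $Z_n$ with $\Xi/(u^n-1)\Xi$.

\begin{lem}   \label{lem:sylow}
 \begin{enumerate}[\rm(a)]
  \item $W$ acts faithfully on $Z$, and $C_\bG^\circ(Z)=\bL$.
  \item If $(*)$ holds, then $L_n=Z_n\times L_n^0$ for an $\ell'$-group $L_n^0$.
 \end{enumerate}
 If $\bG$ is as in the introduction, then moreover:
 \begin{enumerate}[\rm(a)]
  \item[\rm(c)] Hypothesis $(*)$ holds.
  \item[\rm(d)] $N$ contains a Sylow $\ell$-subgroup $R$ of $X$, and $Z$ is
   characteristic in $R$.
  \item[\rm(e)] $N$ has no quotient of order $\ell$.
 \end{enumerate}
\end{lem}

\begin{proof}
The group $W$ acts faithfully on $\Xi$, hence on $\Xi/\ell\Xi$ by Minkowski's
lemma, and so on $Z$. Thus the relative Weyl group of $\bS$ in $C_\bG^\circ(Z)$
is trivial, and $\bS$ is central in that group. This gives (a). For (b), $F$
acts on $L_n/Z_n$ as an automorphism of $\ell$-power order, and by Lang's theorem
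its fixed group is $\bL^F/Z$. So $L_n/Z_n$ is an $\ell'$-group, and $Z_n$ is
central.

If (c) fails, some $F$-stable maximal torus of $\bL$ has a factor
$\Phi_{e\ell^j}$ with $j\ge1$ in its order polynomial. On this torus the
$\ell$-part of $\phi$ lies in the Weyl group of $\bG$, since graph automorphisms
have order at most~$3$. It centralises $\bS$, so it lies in the Weyl group of
$\bL$. The $\ell'$-part of $\phi$ then defines a torus of $\bL$ whose
$\Phi_e$-part is larger than $\bS$, which is impossible.

Let $R$ be a Sylow $\ell$-subgroup of $N$. An abelian normal subgroup of $R$
acts quadratically on $Z$. An element of order $\ell$ of $W$ has a Jordan block
of size at least $\ell-1\ge4$ on $\Xi/\ell\Xi$. So $Z$ is the unique maximal
abelian normal subgroup of $R$. By (a) we get $N_X(R)\le N$, and (d) follows.

Let $H\in\cA$. The Galois conjugates of $H$ span the complexified cocharacter
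space of an $F$-stable subtorus of $\bS$. Let $\bM_H$ be its centraliser. Then
$N_H:=N_{\bM_H}(\bS)^F$ is the pointwise stabiliser of $H$ in $N$, and
$W_H=N_H/\bL^F$ is cyclic, non-trivial and of order dividing $2e$. As $\bG$ is
simply connected, $\Xi$ is generated by the projections of the coroots to this
eigenlattice. Those of the coroots of $\bM_H$ lie in the line on which $W_H$
acts non-trivially. Hence $\Xi=[\Xi,W]$ and $Z=[Z,N]$. Since $W$ is generated by
the $\ell'$-groups $W_H$, we obtain (e).
\end{proof}

We keep the notation $\bM_H$, $N_H$, $W_H$ from this proof.

\subsection{Deligne--Lusztig varieties and braid groups}   \label{subsec:DL}
For the moment let $\bL$ be any $F$-stable Levi subgroup. A \emph{gallery} is a
sequence $\gamma=(\bU_0,\ldots,\bU_r)$ of unipotent radicals of parabolic
subgroups with Levi complement $\bL$, such that $\bU_r=F(\bU_0)$. Put
$$Y(\gamma)=\{(g_i\bU_i)_{0\le i\le r}\mid g_i^{-1}g_{i+1}\in\bU_i\bU_{i+1},\
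  g_r\bU_r=F(g_0\bU_0)\}.$$
This is a Deligne--Lusztig variety for $\bG^r$, see \cite[\S6]{BDR}. So the
degree formula for Lusztig induction \cite[Prop.~12.17]{DM91} applies to it, and
if $\bL$ is a torus its virtual cohomology affords $R_\bL^\bG$
\cite[Cor.~4.3]{DL}. The group $\bG^F$ acts on the left with stabilisers of order
prime to $\ell$, and $\bL^F$ acts freely on the right.

We treat universal homeomorphisms as isomorphisms; this does not affect
cohomology. Say that $\bU'$ lies \emph{between} $\bU$ and $\bU''$ if its set of
roots lies between the intersection and the union of theirs. Deleting a term of
$\gamma$ which lies between its neighbours does not change $Y(\gamma)$. Neither
does the passage to $(\bU_1,\ldots,\bU_r,F(\bU_1))$.

If a finite group acts on a variety $Y$, Rickard \cite{Ri} represents $\RG_c(Y)$
by a bounded complex $\GG_c(Y)$ of $\ell$-permutation modules, whose vertices
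lie in point stabilisers. For an $\ell$-subgroup $Q$, the restriction map
$\GG_c(Y)\to\GG_c(Y^Q)$ becomes a homotopy equivalence under the Brauer functor
$\Br_Q$. See also \cite[\S2]{Ro02}.

\begin{lem}   \label{lem:split}
 Let $E=\End^\bullet_{\ZZ_\ell\bG^F}(\GG_c(Y(\gamma),\ZZ_\ell))$. The natural map
 $\eta:\ZZ_\ell\bL^F\to E$ of complexes of $\bL^F$-bimodules has a left inverse
 $\varepsilon$. Up to a unit of $\ZZ_\ell$ it is given in degree zero by
 $$\varepsilon_0(f)=\frac1{|\bG^F|}\sum_{l\in\bL^F}
   \operatorname{tr}(fl^{-1})\,l,$$
 where $\operatorname{tr}$ is the alternating trace.
\end{lem}

\begin{proof}
The trace of an endomorphism of a projective $\ZZ_\ell\bG^F$-module is divisible
by $|\bG^F|$, and the alternating trace vanishes on boundaries. So
$\varepsilon_0$ is a map of complexes of bimodules. By the degree formula,
$\varepsilon_0(1)=\pm|\bG^F:\bL^F|_p^{-1}$, where $p$ is the defining
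characteristic.
\end{proof}

We return to $\bL=C_\bG(\bS)$. Call $v\in V$ \emph{generic} if
$\operatorname{Re}\alpha(v)\ne0$ for all roots $\alpha$ outside $\bL$. In that
case let $\bU(v)$ be the unipotent radical whose roots are those with
$\operatorname{Re}\alpha(v)>0$. Then $F(\bU(v))=\bU(\zeta v)$. The idea of
rotating an eigenvector is taken from \cite{DM14,HN}.

Let $v\in V^\circ$. Call a discrete set $\Theta\subset\RR$ \emph{admissible} if
$\Theta+n/e=\Theta$, consecutive elements differ by at most $1/2$, and
$\exp(2\pi ix)v$ is generic for all $x\in\Theta$. Put
$\bU_x=\bU(\exp(2\pi ix)v)$. Let $Y_n(v)$ be the variety of families
$(g_x\bU_x)_{x\in\Theta}$ such that
$$g_x^{-1}g_{x'}\in\bU_x\bU_{x'}\ \text{ for consecutive }x<x',\qquad
  g_{x+n/e}\bU_{x+n/e}=F^n(g_x\bU_x).$$
This is the variety of a gallery for $F^n$. If $\Theta\subset\Theta'$ are
admissible, forgetting terms is an isomorphism, and these isomorphisms are
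transitive. So $Y_n(v)$ is independent of $\Theta$. A set which is admissible for
$v$ is admissible for all nearby vectors and gives the same variety. Hence
$v\mapsto Y_n(v)$ is a local system of varieties, with actions of $X_n$ and
$L_n$, on the connected space $V^\circ$.

Transport along a small rotation of $v$ agrees with the corresponding shift of
the index $x$, so the same holds for every rotation. In particular, on $Y_1(v)$
transport around the loop $\exp(2\pi ix)v$, $0\le x\le1$, is $F^e$.

Fix $v_0\in V^\circ$ and put $Y=Y_1(v_0)$. If a finite group $\Delta$ acts
linearly on $V$ and preserves $V^\circ$, let $B(\Delta)$ be the group of pairs
consisting of an element $h\in\Delta$ and a homotopy class of paths in $V^\circ$
from $hv_0$ to $v_0$. It is an extension of $\Delta$ by the pure braid group
$\pi_1(V^\circ)$. Right multiplication by $h^{-1}$, for $h\in N$, maps $Y_n(v)$
to $Y_n(hv)$. So the action of $\bL^F$ on $Y$ extends to an action of
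$B:=B(N)$ which commutes with $X$.

Now let $\bG$ be as in the introduction and let $R$ be as in
Lemma~\ref{lem:sylow}(d). By \cite[\S2.5]{GLS} we have
$\Gamma=\hat\Gamma/\langle F\rangle$ for a group $\hat\Gamma$ generated by
bijective endomorphisms of $\bG$ which commute with $F$. It stabilises $Z$, hence
$\bL$, $\bS$ and $N$. An element $h\in\hat\Gamma$ acts on $V$ as $q^{d(h)}$ times
an isometry, where $d:\hat\Gamma\to\QQ$ is a homomorphism with $d(F)=1$. Put
$$h*v=q^{-d(h)}\exp(-2\pi i\,d(h)/e)\,hv,\qquad (h\cdot g)_x=h(g_{x-d(h)/e}).$$
This defines a linear action on $V$, covered by isomorphisms
$Y_1(v)\to Y_1(h*v)$. The element $F$ acts trivially in both. So $\Gamma$ acts,
and then so does $\tN$, through the map $\tN\to\Gamma$ given by conjugation. We
obtain an action of $X\rtimes\tB$ on $Y$, where $\tB=B(\tN)$. The elements of
$C_\tX(X)$, with constant paths, act trivially. Thus the construction $\Psi$ of
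Section~\ref{subsec:ind} applies to
$$M=\bigoplus_iH^i_c(Y,K).$$

\subsection{Intertwining functors}
Let $*$ denote convolution with compact supports on $D^b_c(\bG,k)$, let
$\delta_\bU$ be the constant sheaf on a closed subgroup $\bU$, and let $\DD$ be
Verdier duality. We write $\approx$ for isomorphism up to shift. If $\bU'$ lies
between $\bU$ and $\bU''$, then
$\delta_\bU*\delta_{\bU'}*\delta_{\bU''}\approx\delta_\bU*\delta_{\bU''}$.

Fix a maximal torus $\bT$. For a Borel subgroup $\bT\bU$, let $\cD(\bU)$ be the
triangulated category generated by the complexes which are equivariant for right
translation by $\bT\bU$ against a Kummer local system on $\bT$. Convolution on
the right with $\delta_{\bU'}$ is a functor $I_{\bU'\bU}:\cD(\bU)\to\cD(\bU')$.
The \emph{full twist} is $\Pi=I_{\bU\bU^-}I_{\bU^-\bU}$, where $\bU^-$ is
opposite to $\bU$. The following facts are standard, see \cite[\S3]{LY} and
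\cite[\S4]{Ete24}.

\begin{lem}   \label{lem:radon}
 \begin{enumerate}[\rm(a)]
  \item $I_{\bU\bU'}$ is an equivalence. Up to shift, its inverse is its right
   adjoint $\DD I_{\bU'\bU}\DD$.
  \item $\Pi I_{\bU'\bU}\approx I_{\bU'\bU}\Pi$.
  \item Apply $j$ of these functors or their inverses to a Kummer local system
   of rank one on a coset $g\bT\bU$. Then every stalk of the result has total
   dimension at most $3^{j\dim\bU}$.
 \end{enumerate}
\end{lem}

\begin{proof}
Each functor is a product of at most $\dim\bU$ functors for adjacent Borel
subgroups. For these one works on the fibres of a $\mathbb P^1$-bundle. The
kernel of the composite in (a) vanishes off the diagonal. Indeed, a Kummer sheaf
on $\mathbb G_m$, extended by $!$ at $0$ and by $*$ at $\infty$, has no
cohomology. On the diagonal the kernel has rank one. This gives (a). The same
computation shows that an elementary functor or its inverse takes a local system
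of rank one on a Bruhat cell to an extension of at most three shifts of such.
This gives (c). For (b), the relation for ``between'' gives
$I_{\bU'^-\bU'}I_{\bU'\bU}\approx I_{\bU'^-\bU^-}I_{\bU^-\bU}$, and we apply this
twice.
\end{proof}

\section{The endomorphism algebra}   \label{sec:End}

In this section $\bG$ is any connected reductive group satisfying $(*)$. For a
complex $P$ over $k$, let $\|P\|$ be the total dimension of its cohomology. Put
$Y_n=Y_n(v_0)$ and
$$\cR_n=\RG_c(Y_n,k)\otimes^{\mathbb L}_{kL_n}-.$$
For simple $kL_n^0$-modules $\nu,\nu'$ and a homomorphism from $Z_n$ to a finite
abelian $\ell$-group $Q$, let
$$h_n(\nu',\nu,Q)=\big\|\RHom_{kX_n}\big(\cR_n(kZ_n\otimes\nu'),\,
  \cR_n(kQ\otimes\nu)\big)\big\|.$$
Our aim is to bound $h_1(\nu',\nu,1)$.

\subsection{Base change}
The map $F^n$ acts on the $\ell'$-group $L_{n\ell}^0$ with order dividing $\ell$
and with fixed group $L_n^0$. We write $\nu\mapsto\tilde\nu$ for the inverse of
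the Glauberman correspondence. It is injective and commutes with $N$.

\begin{lem}   \label{lem:smith}
 If $Z_{n\ell}\to Q$ is an $F^n$-invariant homomorphism, then
 $$h_n(\nu',\nu,Q)\le h_{n\ell}(\tilde\nu',\tilde\nu,Q).$$
\end{lem}

\begin{proof}
Give $\bG^\ell$ the Frobenius endomorphism
$(g_j)_j\mapsto(F^n(g_{j+1}))_j$, and form the variety of the gallery
$(\bU_x^\ell)$ with period $n/e$. Projection to one factor is a universal
homeomorphism onto $Y_{n\ell}$, and we use this model of $Y_{n\ell}$. The cyclic
shift $\tau$ of the factors acts on it with fixed point variety $Y_n$. By Lang's
theorem $H^1(\langle\tau\rangle,Z_{n\ell})=1$. So the fixed point variety of
$\tau$ on $Y_{n\ell}\times_{Z_{n\ell}}Q$ is $Y_n\times_{Z_n}Q$.

Write $\Br=\Br_{\langle\tau\rangle}$. We use two facts.
\begin{enumerate}[\rm(1)]
 \item If a map of bounded complexes of permutation
  $k\langle\tau\rangle$-modules becomes a quasi-isomorphism under $\Br$, it
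  induces an isomorphism on Tate cohomology. Indeed, its cone is homotopy
  equivalent to a complex without trivial summands, that is, to a complex of
  free modules.
 \item If $P$ is an $\ell$-permutation module for
  $X_{n\ell}\rtimes\langle\tau\rangle$ which is projective over $X_{n\ell}$, the
  natural map of coinvariants $\Br(P)_{X_n}\to\Br(P_{X_{n\ell}})$ is an
  isomorphism. It suffices to check this for the permutation module on an
  $X_{n\ell}$-free set. By Lang's theorem each $\tau$-stable orbit contains a
  fixed point, and its fixed points form a single $X_n$-orbit.
\end{enumerate}

Let $D$ be the $\nu'$-isotypic part of $\GG_c(Y_n,k)$ and $D_Q$ the
$\nu$-isotypic part of $\GG_c(Y_n\times_{Z_n}Q,k)$. Define $\tilde D$ and
$\tilde D_Q$ in the same way at level $n\ell$. The Brauer homomorphism takes the
central idempotent of $\tilde\nu$ to that of $\nu$. So restriction and projection
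give maps $\tilde D\to D$ and $\tilde D_Q\to D_Q$ which become homotopy
equivalences under $\Br$. They induce maps
$$\tilde E:=(\tilde D^*\otimes\tilde D_Q)_{X_{n\ell}}\longleftarrow
  (D^*\otimes\tilde D_Q)_{X_n}\longrightarrow(D^*\otimes D_Q)_{X_n}.$$
The terms of $D^*$ are projective over $X_n$, and $\tau$ acts trivially on them.
Together with (2), this shows that (1) applies to both maps. Since $\tau$ acts
trivially on the right hand complex,
$$\dim\hat H^0(\langle\tau\rangle,\tilde E)
  =\dim\nu'\cdot\dim\nu\cdot h_n(\nu',\nu,Q).$$

The module $\tilde\nu$ extends to $L_{n\ell}^0\rtimes\langle\tau\rangle$. Its
algebra of linear endomorphisms is a block of $kL_{n\ell}^0$, hence a permutation
$k\langle\tau\rangle$-module with $(\dim\nu)^2$ trivial summands. So, up to free
summands, $\tilde\nu$ is a sum of $\dim\nu$ copies of $k$, or of $\dim\nu$ copies
of its Heller translate. The same holds for $\tilde\nu'$. Now
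$\tilde E\cong\tilde\nu'\otimes\tilde\nu^*\otimes E'$ for a complex $E'$ of
$k\langle\tau\rangle$-modules with
$\|E'\|=h_{n\ell}(\tilde\nu',\tilde\nu,Q)$. Every Tate cohomology group of $E'$
has dimension at most $\|E'\|$, and the lemma follows.
\end{proof}

\subsection{An estimate for large fields}
Let $\bT$ be an $F^n$-stable maximal torus of $\bL$. By
Lemma~\ref{lem:sylow}(b) we have $X_*(\bT)\otimes\ZZ_\ell=\Xi\oplus\Xi'$, where
$F^n-1$ is invertible on $\Xi'$. The summand $\Xi'$ is the preimage of the
analogous summand for $\bL/[\bL,\bL]$. So the projection $\pr$ onto $\Xi$ does not
depend on $n$ and is compatible with conjugation by $\bL$.

Suppose that $\bT$ is $F$-stable and that an element $w$ of the Weyl group
$W_\bG$ of $\bG$ stabilises $\Xi'$. Then $w$ stabilises an eigenspace of $\phi$
for a primitive $e$th root of unity, and hence all its Galois conjugates. So $w$
normalises $\bS$ and commutes with $F$ on it; that is, $w$ represents an element
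of $W$. By avoiding finitely many proper subspaces, we can therefore choose a
surjective linear form $\mu:\Xi\to\ZZ_\ell$ such that:
\begin{itemize}
 \item if $w\in W_\bG$ does not represent an element of $W$, then
  $\mu\circ\pr\circ w^{-1}$ does not vanish on $\Xi'$;
 \item the forms $\mu\circ w^{-1}$, for $w\in W$, are distinct.
\end{itemize}

\begin{prop}   \label{prop:estimate}
 There is a constant $c_0$ with the following property. Let $m$ be a power of
 $\ell$, let $n=m^2$, and map $Z_n$ to $Q=\ZZ/m\ZZ$ by $\mu$. Then for all
 $\nu,\nu'$,
 $$h_n(\nu',\nu,Q)\le m\,|\{w\in W\mid{}^w\nu'\cong\nu\}|+c_0.$$
\end{prop}

\begin{proof}
A constant will mean a number independent of $m$, $\nu$ and $\nu'$. Write
$F'=F^n$, $\cR=\cR_n$ and $\Lambda=kQ=k[t]/(t^m)$, so that $y\in\Xi$ acts on
$\Lambda$ as $(1+t)^{\mu(y)}$. Let $\cS$ be the group algebra of $\Xi$ over
$k[[t]]$. For $w\in W$ define a homomorphism of $k[[t]]$-algebras
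$$\theta_w:\cS\to k[[t]],\qquad y\mapsto(1+t)^{\mu(w^{-1}y)},$$
and let $\fp_w$ be its kernel. The $\theta_w$ are distinct.

Let $P$ be a perfect complex of $kL_n$-modules and $P'$ a bounded complex of
$\Lambda L_n^0$-modules. Then
$$\sH(P,P')=H^*\RHom_{kX_n}(\cR P,\cR P')$$
is an $\cS$-module, with $\Xi$ acting through $P$ and $t$ acting through $P'$.
Lemma~\ref{lem:split} gives a natural decomposition
\begin{equation}   \label{eq:split}
 \sH(P,P')=H^*\RHom_{kL_n}(P,P')\oplus\sH'(P,P'),
\end{equation}
and $\cS$ acts on the first summand through $\theta_1$.

\smallskip\noindent
\emph{Step 1: passage to Borel subgroups.} After moving $v_0$ we may take
$\Theta=\frac1{2e}\ZZ$. Renumber the resulting gallery of $Y_n$ as
$(\bU_0,\ldots,\bU_{2n})$. Write $n=je+n_0$ with $0\le n_0<e$. The gallery makes
$j$ full turns and then $2n_0$ further steps.

By \cite[Cor.~7.7]{DL} there is an $F'$-stable maximal torus $\bT$ of $\bL$ such
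that the ordinary lift of $\nu'$ occurs in a Deligne--Lusztig character of $\bT$.
Let $\bT\bV$ be a Borel subgroup of $\bL$, and take the gallery
$$(\bV_0,\ldots,\bV_s)=(\bV,\bV^-,\bV,\ldots,\bV^-,\bV,F'(\bV))$$
of $\bL$ with $j$ full turns. Let $Y_\bL$ be its variety. The natural map from
$Y_\bL$ to the $\ell$-part of $(\bL/[\bL,\bL])^{F'}$, which is isomorphic to
$Z_n$, gives a decomposition $Y_\bL=Z_n\times Y^0$. Here $Y^0$ is stable under
$L_n^0$ and under the $\ell'$-part of $\bT^{F'}$. As $kL_n^0$ is semisimple, a
shift of $kZ_n\otimes\nu'$ is a direct summand of $P=\RG_c(Y_\bL,k)$.

Make the same choices for $\nu$, and denote them by $\bT'$, $\bV_i'$ and
$Y_\bL'$. Then there is a character $\theta:\bT'^{F'}\to\Lambda^\times$,
extending the given character of $Z_n$, such that a shift of $\Lambda\otimes\nu$
is a direct summand of
$P'=\RG_c(Y_\bL',k)\otimes^{\mathbb L}_{\bT'^{F'}}\theta$.

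Consider the gallery of $\bG$
$$\gamma=(\bV_0\bU_0,\ldots,\bV_s\bU_0,\bV_s\bU_1,\ldots,\bV_s\bU_{2n}),$$
and define $\gamma'$ likewise. By transitivity, $\cR P=\RG_c(Y(\gamma),k)$ and
$\cR P'=\RG_c(Y(\gamma'),k)\otimes^{\mathbb L}_{\bT'^{F'}}\theta$.

Let $\delta_\gamma$ be the convolution of the constant sheaves on the terms of
$\gamma$, and $\delta_\gamma^{\rm op}$ their convolution in the reverse order.
The $\delta_{\bV_i}$ commute with the $\delta_{\bU_{i'}}$. So a full turn of the
$\bV_i$ and a full turn of the $\bU_i$ combine to a full twist of $\bG$. Thus
convolution with $\delta_\gamma$ is the product of $\Pi^j$ and at most $2e+1$
intertwining functors. The same holds for $\gamma'$, with the same $j$.

\smallskip\noindent
\emph{Step 2: a filtration.} Let $\mathrm{La}(g)=g^{-1}F'(g)$ be the Lang map.
The variety of all $g\in\bG$ together with a factorisation of $\mathrm{La}(g)$
along the terms of $\gamma$ is an iterated affine space bundle over $Y(\gamma)$.
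Hence
$$\cR P\approx\RG_c(\bG,\mathrm{La}^*\delta_\gamma).$$
Let $\cE_\theta$ be the local system on $\bT'$ attached to $\theta$ by the Lang
covering, and let $\bB'=\bT'\bV_0'\bU_0$. The complex $\cE_\theta*\delta_{\gamma'}$
is equivariant for $F'$-twisted conjugation by $\bB'$. So its pull-back under
$\mathrm{La}$ descends to $\bG/\bB'$, and there its cohomology is $\cR P'$ up to
shift. As $\mathrm{La}$ is \'etale and $\bG/\bB'$ is proper, the dual of $\cR P'$
is obtained in the same way from
$$\cK=\DD(\cE_\theta*\delta_{\gamma'}).$$

The dual of $\RHom(\cR P,\cR P')$ is $\cR P\otimes^{\mathbb L}_{kX_n}(\cR P')^*$.
The map $(g,g'\bB')\mapsto(\mathrm{La}(g),g^{-1}g'\bB')$ identifies
$X_n\backslash(\bG\times\bG/\bB')$ with $\bG\times\bG/\bB'$. By the K\"unneth
formula, $\sH(P,P')$ is therefore dual to $H^*(\bG/\bB',\cF)$, for a complex
$\cF$ with stalks
$$\cF_{g\bB'}=\RG_c(\bG,\delta_\gamma\otimes\cK_g)
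  =(\cK_g*\delta_\gamma^{\rm op})_1.$$
Here $\cK_g$ is the pull-back of $\cK$ under $h\mapsto g^{-1}hF'(g)$.

The complex $\cF$ is equivariant for $\bT^{F'}\bV_0\bU_0$. The orbits of
$\bV_0\bU_0$ on $\bG/\bB'$ are $|W_\bG|$ affine spaces. Each contains a unique
point $g\bB'$ with $g\bT'g^{-1}=\bT$, and contributes a shift of the stalk at that
point. Let $\sH_g$ be the dual of the cohomology of this stalk. Then $\sH(P,P')$
has a filtration by $\cS$-modules whose factors are subquotients of the $\sH_g$.
After conjugating $\bT'$ to $\bT$ by an element of $\bL$, we regard $g$ as an
element of $W_\bG$. The orbits with $g\in\bL$ make up the closed subvariety
$\bL\bB'/\bB'$.

\smallskip\noindent
\emph{Step 3: the pieces.} We claim:
\begin{enumerate}[\rm(i)]
 \item There is a constant $c$ such that $\sH(P,P')$ is generated by $c$ elements
  over $\Lambda$.
 \item If $g$ represents $w\in W$, then $\fp_w$ annihilates $\sH_g$. Otherwise a
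  constant power of $t$ annihilates $\sH_g$.
 \item $\|\RG(\bL\bB'/\bB',\cF)\|=\|\RHom_{kL_n}(P,P')\|$.
\end{enumerate}

For (i), first replace $\theta$ by its reduction modulo $t$. By Step~1 and
Lemma~\ref{lem:radon}(a), $\cK_g$ is obtained from a local system of rank one on a
coset of a Borel subgroup containing $\bT$ by applying $\Pi^{-j}$ and at most
$2e+1$ inverse intertwining functors. Convolution with $\delta_\gamma^{\rm op}$
then applies $\Pi^j$ and at most $2e+2$ intertwining functors. The powers of $\Pi$
cancel by Lemma~\ref{lem:radon}(b). So by Lemma~\ref{lem:radon}(c) the sum of the
dimensions of the $\sH_g$ is at most a constant $c$. It follows that for the
original $\theta$ the perfect complex $\RHom(\cR P,\cR P')$ is represented by free
$\Lambda$-modules of total rank at most $c$. Since $\Lambda$ is a principal ideal
ring, this proves (i).

For (ii), restrict $\cK_g*\delta_\gamma^{\rm op}$ to $\bT$. The restriction is
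equivariant for $F'$-twisted conjugation by $\bT$. So the duals of its cohomology
sheaves are the local systems attached to the $\bT^{F'}$-module $\sH_g$ by the
Lang covering. On the other hand, $\cK_g$ is equivariant for left translation by
$\bT$ against the dual of ${}^g\cE_\theta$, and convolution on the right preserves
this property. Comparing monodromies, we find that for
$y\in X_*(\bT)\otimes\ZZ_\ell$ the element $\pr(y)\in\Xi$ acts on $\sH_g$ as
$$(1+t)^{\mu(\pr(g^{-1}y))}.$$
If $g$ represents $w\in W$, this says that $\fp_w\sH_g=0$. If not, there is
$y\in\Xi'$ for which the exponent $a$ is non-zero, and $a$ can be taken to depend
only on the element of $W_\bG$. Then $(1+t)^a-1$ annihilates $\sH_g$.

For (iii), put $\cK_\bL=\cE_\theta*\delta_{\bV_0'}*\cdots*\delta_{\bV_s'}$, a
complex on $\bL$. The group $\bL$ normalises every $\bU_i$. So on $\bL\bB'/\bB'$
we may integrate over the $\bU_i$ first. This replaces $\delta_\gamma$ by
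$\delta_{\bV_0}*\cdots*\delta_{\bV_s}$, and $\cK$ by the restriction to $\bL$ of
$$\DD(\cK_\bL*\delta_{\bU_0}*\cdots*\delta_{\bU_{2n}})*
  \delta_{\bU_{2n}}*\cdots*\delta_{\bU_0}\approx\DD(\cK_\bL*\delta_{\bU_0}).$$
This isomorphism is the adjunction map of Lemma~\ref{lem:radon}(a) for the groups
$\bV_s'\bU_i$, so it is equivariant for twisted conjugation. The restriction of
the right hand side to $\bL$ is a shift of $\DD\cK_\bL$. Hence on $\bL\bB'/\bB'$
the complex $\cF$ is a shift of the complex which Step~2 produces for $\bL$ in
place of $\bG$. This proves (iii).

\smallskip\noindent
\emph{Step 4: conclusion.} By (ii), for each $g\notin\bL$ we can choose an element
of $\cS\setminus\fp_1$, independent of $m$, $\nu$ and $\nu'$, which annihilates
$\sH_g$. Let $f$ be the product of these elements. By (iii),
$$\dim f\sH(P,P')\le\|\RHom_{kL_n}(P,P')\|.$$
On the first summand in \eqref{eq:split}, $f$ acts as $t^a$ times a unit, where
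$a$ is a constant. By (i) its kernel there has dimension at most $ac$. Hence
$\dim f\sH'(P,P')\le ac$, and $f_1=t^{ac}f$ annihilates $\sH'(P,P')$.

Put $\sH=\sH(kZ_n\otimes\nu',\Lambda\otimes\nu)$, a direct summand of $\sH(P,P')$.
By the naturality of \eqref{eq:split}, $f_1\sH$ has dimension at most $m$, and it
is zero unless $\nu'\cong\nu$. Let $w\in W$. As $Y_n(v_0)\cong Y_n(wv_0)$, there is
an isomorphism $\cR(kZ_n\otimes\nu')\cong\cR(kZ_n\otimes{}^w\nu')$ which twists the
action of $Z_n$ by $w$. So the $W$-conjugates $f_w\notin\fp_w$ of $f_1$ satisfy
$$\sum_{w\in W}\dim f_w\sH\le m\,|\{w\in W\mid{}^w\nu'\cong\nu\}|.$$

By (ii) there is a constant $b$ such that $t^b\prod_w\fp_w^b$ annihilates $\sH$. A
prime ideal of $\cS$ which contains $\fp_w$ and $f_w$ contains the non-zero power
series $\theta_w(f_w)$, and so it contains $t$. Hence the ideal generated by
$t^b\prod_w\fp_w^b$ and all the $f_w$ contains a constant power $t^{b'}$. Then
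$t^{b'}\sH\subseteq\sum_wf_w\sH$, and $\dim\sH\le\dim t^{b'}\sH+b'c$ by (i). We
take $c_0=b'c$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:End}}
We prove the theorem for $Y=Y_1(v_0)$ and every $\bG$ satisfying $(*)$.

Let $\nu,\nu'$ be simple $kL_1^0$-modules, and denote their iterated Glauberman
correspondents by the same letters. Take $m$, $n=m^2$ and $Q$ as in
Proposition~\ref{prop:estimate}. Since $u^m\equiv1\pmod m$, the map $Z_n\to Q$ is
$F^m$-invariant. It is trivial on $Z_m$, which is the group of $m$th powers in
$Z_n$. So Lemma~\ref{lem:smith} gives
$$m\,h_1(\nu',\nu,1)\le m\,h_m(\nu',\nu,1)=h_m(\nu',\nu,Q)\le h_n(\nu',\nu,Q).$$
For $m>c_0$ we conclude that
$$h_1(\nu',\nu,1)\le|\{w\in W\mid{}^w\nu'\cong\nu\}|.$$
Let $E=\RHom_{\ZZ_\ell X}(C,C)$, with $\bL^F$ acting through the second argument.
We multiply the last inequality by $\dim\nu\cdot\dim\nu'$ and sum over $\nu$ and
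$\nu'$. This shows that $E$ is represented by free $\ZZ_\ell Z$-modules of total
rank at most $|W|\,|L_1^0|$.

Choose representatives in $B$ for the elements $w\in W$, and let $a_w^*$ be the
automorphisms of $E$ which they induce through the first argument. With $\eta$ and
$\varepsilon$ as in Lemma~\ref{lem:split}, consider the maps
$$\bigoplus_{w\in W}\ZZ_\ell\bL^F\xrightarrow{\ (a_w^*\eta)\ }E
  \xrightarrow{\ (\varepsilon(a_w^*)^{-1})\ }\bigoplus_{w\in W}\ZZ_\ell\bL^F.$$
The diagonal entries of the composite are equal to $1$. An entry $r$ off the
diagonal satisfies $r(z-{}^wz)=0$ for some $w\ne1$ and all $z\in Z$. As $W$ acts
faithfully on $Z$, it lies in the ideal $J$ of $\ZZ_\ell\bL^F$ generated by the
radical of $\ZZ_\ell Z$. So the composite is invertible and the first map is split
injective. By the bound on the rank it is an isomorphism. This proves (a)
and~(b). \qed

\medskip
We write $A=\End(C)^{\rm op}$, a quotient of $\ZZ_\ell B$ of rank $|N|$. By (a),
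the $KX$-modules $H_c^i(Y,K)$ are pairwise disjoint. Hence
$K\otimes A=\End_{KX}(M)^{\rm op}$, and this algebra is semisimple.

\section{The inductive condition for groups of Lie type}   \label{sec:Lie}

In this section $\bG$ is as in the introduction. Let $\mathfrak m$ be the maximal
ideal of the ring of integers of $\bar K$. If $c\in1+\mathfrak m$ and $x\in\QQ$
has denominator prime to $\ell$, there is a canonical power
$c^x\in1+\mathfrak m$. Its formation commutes with $\cG$.

\subsection{Rank one}
For $H\in\cA$, the group $B(N_H)$ formed for $\bM_H$ is
$$B_H=\{(h,x)\in N_H\times\QQ\mid h\text{ acts on $V/H$ as }\exp(-2\pi ix)\}.$$
Here $x$ is the winding number of a path around $H$, and it lies in
$\frac1{2e}\ZZ$. Small paths near a general point of $H$ give a homomorphism
$B_H\to B$, well defined up to conjugation.

\begin{lem}   \label{lem:rank1}
 There are elements $p_{H,\xi}\in1+\mathfrak m$, for $H\in\cA$ and
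 $\xi\in\Irr(N_H)$, such that every $\bar K\otimes A$-module restricts to $B_H$
 as a direct sum of representations
 $$(h,x)\mapsto\xi(h)\,p_{H,\xi}^{\,x}.$$
 They depend only on the $\tN$-orbit of $(H,\xi)$, and
 $p_{H,\sigma\xi}=\sigma(p_{H,\xi})$ for $\sigma\in\cG$.
\end{lem}

\begin{proof}
Let $\bM=\bM_H$. Take $v=v_1+\epsilon v_2$ with $v_1$ a general point of $H$,
$v_2\notin H$ and $\epsilon>0$ small. Then $\bU_x$ is the product of the radical
for $\bM\le\bG$ defined by $v_1$ and the radical for $\bL\le\bM$ defined by $v_2$.
Termwise multiplication gives the transitivity isomorphism between $Y_1(v)$ and
the product over $\bM^F$ of the two corresponding varieties. It is compatible with
transport in $v_2$. So $B_H$ acts through the second factor, and we may replace
$\bG$ by $\bM$, which satisfies $(*)$.

Then $B=B_H$, and its central element $\pi=(1,1)$ acts as $F^{\pm e}$. Let $f\in A$
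be the element induced by $F^e$. By the Lefschetz formula, for $j\ge1$ the
coefficient of $l$ in $\varepsilon_0(f^j)$ is the number of $y\in Y$ with
$F^{ej}(y)=yl^{\pm1}$, divided by $|X|$. This is a count of $X$-orbits with weights
in $\ZZ_\ell$. Modulo $\ell$, only the orbits that are stable under the right
action of $Z$ contribute.

Let $y=(g_x\bU_x)$ lie in such an orbit. Its stabiliser in $X$ has order prime to
$\ell$, so there is a homomorphism $\iota:Z\to X$ with $\iota(z)y=yz$. Complements
to $\bU_x$ in $Z\bU_x$ are conjugate, and $C_{\bU_x}(Z)=1$. Hence there are unique
representatives $g_x$ with $g_x^{-1}\iota(z)g_x=z$ for all $z\in Z$. Then
$g_x^{-1}g_{x'}$ is an element of $\bU_x\bU_{x'}$ centralised by $Z$, so it is
trivial. Thus all $g_x$ are equal, and by uniqueness they lie in $X$. So the only
stable orbit is that of the point $(\bU_x)$. It is regular, and $F^e$ fixes it
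pointwise. We conclude that $\varepsilon_0(f^j)\equiv1\pmod\ell$.

Write $f=\sum_wa_wr_w$ in the basis of Theorem~\ref{thm:End}, with $a_1=1$. As $f$
commutes with $Z$, we have $r_w\in J$ for $w\ne1$. Hence
$r_1^j\varepsilon_0(1)\equiv1$ modulo $J$ for $j=1,2$, and $r_1\equiv1$ modulo $J$.
So $\pi\in1+JA$, and $\pi^x$ is defined for $x\in\ZZ_\ell$. The map
$h\mapsto(h,x)\pi^{-x}$ is a homomorphism $N_H\to A^\times$. By Nakayama's lemma
and a comparison of ranks it induces an isomorphism $\ZZ_\ell N_H\to A$. Let
$p_{H,\xi}$ be the scalar by which $\pi$ acts in $\xi$. The construction is
canonical and defined over $\ZZ_\ell$, which gives the last assertion.
\end{proof}

\subsection{Deformation}
We use three known theorems.
\begin{itemize}
 \item[(S)] Every $\psi\in\Irr(\bL^F)$ extends to its stabiliser in $N$
  (Sp\"ath \cite{Sp09,Sp10}).
 \item[(F)] In characteristic zero, the generic Hecke algebra of a complex
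  reflection group $W^0$ is free of rank $|W^0|$ over its ring of parameters (see
  \cite{Eti}).
 \item[(R)] Suppose that $W^0$ is defined over a number field with $r$ roots of
  unity. Then the irreducible characters of that algebra are Laurent polynomials
  in the $r$th roots of the parameters (Malle \cite{Ma99}).
\end{itemize}

Take one indeterminate $c_{H,\xi}$ for each $\tN$-orbit of pairs $(H,\xi)$, and let
$\cO=\bar K[c_{H,\xi}^{\,x}\mid x\in\QQ]$. The group $\cG$ acts on $\cO$ through
the coefficients and by permuting the indeterminates. Let $\Delta$ be a finite
group containing $N$ as a normal subgroup, with a homomorphism $\Delta\to\tN$ which
is the identity on $N$. We define $\bH(\Delta)$ as the quotient of $\cO B(\Delta)$
by the ideal generated by the elements of the algebras $\cO B_H$ that vanish in all
the representations $(h,x)\mapsto\xi(h)c_{H,\xi}^{\,x}$.

We use two specialisations $\cO\to\bar K$. The first, $s_1$, sends every
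$c_{H,\xi}^{\,x}$ to $1$. The second, $s$, sends $c_{H,\xi}^{\,x}$ to
$p_{H,\xi}^{\,x}\in1+\mathfrak m$. It depends on a choice of compatible
$\ell$-power roots of the $p_{H,\xi}$, which we fix. Let $\mathfrak K$ be the
pro-$\ell$ group of those $\bar K$-automorphisms of $\cO$ which multiply each
$c_{H,\xi}^{\,x}$ by a root of unity of $\ell$-power order and fix each
$c_{H,\xi}$. By Lemma~\ref{lem:rank1},
\begin{equation}   \label{eq:kummer}
 \text{for each $\sigma\in\cG$ there is $\kappa\in\mathfrak K$ with }
 \sigma\circ s=s\circ\kappa\circ\sigma.
\end{equation}

\begin{prop}   \label{prop:KZ}
 \begin{enumerate}[\rm(a)]
  \item $\bH(\Delta)$ is free of rank $|\Delta|$ over $\cO$. Its specialisation by
   $s_1$ is $\bar K\Delta$, and the specialisation of $\bH(N)$ by $s$ is
   $\bar K\otimes A$.
  \item The absolutely irreducible characters of $\bH(\Delta)$ have values in
   $\cO$. They are in bijection with $\Irr(\Delta)$ by means of $s_1$.
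 \end{enumerate}
 Write $\vhi_c$ for the character with $s_1(\vhi_c)=\vhi$. Then:
 \begin{enumerate}[\rm(a)]
  \item[\rm(c)] $\vhi\mapsto s(\vhi_c)$ is a bijection
   $\Irr(N)\to\Irr(\bar K\otimes A)$ which preserves degrees.
 \end{enumerate}
\end{prop}

\begin{proof}
The algebra $\bH(\Delta)$ is a crossed product of $\bH(N)$ with $\Delta/N$, so in
(a) we may take $\Delta=N$. For $\psi\in\Irr(\bL^F)$ let $\hat\psi$ be an extension
as in (S), and let $W_\psi$ be the stabiliser of $\psi$ in $W$. By Clifford theory,
$\cO B$ is a product of matrix algebras over the algebras $\cO B(W_\psi)$. Let
$e_H=|W_H\cap W_\psi|$, and let $\sigma_H\in B(W_\psi)$ be a path with winding
number $1/e_H$ around $H$. The relations of $\bH(N)$ become
$$\prod_{\omega^{e_H}=1}\big(\sigma_H-\omega\,c_{H,\xi_\omega}^{1/e_H}\big)=0,$$
where the $\xi_\omega$ are the $e_H$ irreducible characters of $N_H$ above $\psi$.

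Choose equations $\alpha_H$ of the hyperplanes over $\QQ(\zeta)$. For an orbit
$\Omega$ of a subgroup $W'\le W$ on $\cA$, the map
\begin{equation}   \label{eq:wind}
 b\mapsto\frac1{2\pi i}\int_b\ \sum_{H\in\Omega}\frac{d\alpha_H}{\alpha_H}
\end{equation}
is a homomorphism $B(W')\to\frac1{2e}\ZZ$, because $W'$ multiplies
$\prod_{H\in\Omega}\alpha_H$ by roots of unity of $\QQ(\zeta)$. Using these
homomorphisms as exponents, we can twist by a linear character of $B(W_\psi)$ so
that the relations with $e_H=1$ become $\sigma_H=1$ and the others do not change.
The resulting algebra is a crossed product of a specialised Hecke algebra of the
reflection group
$$W^0=\langle W_H\cap W_\psi\mid H\in\cA\rangle$$
with $W_\psi/W^0$. By (F) it is free of rank $|W_\psi|$. So $\bH(N)$ is free of
rank $|N|$. The assertion on $s_1$ is clear from the relations. By
Lemma~\ref{lem:rank1} the specialisation by $s$ maps onto $\bar K\otimes A$, and
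the dimensions agree.

For (b) we identify $\bar K$ with $\CC$ and follow \cite[\S4]{BMR}. Write
$c_{H,\xi}^{\,x}=\exp(2\pi i\,xz_{H,\xi})$ with complex variables $z_{H,\xi}$, and
let $z_H$ be the central element of $\CC N_H$ which acts in $\xi$ as $z_{H,\xi}$.
For $\vhi\in\Irr(\Delta)$, consider the $\Delta$-equivariant connection on
$V^\circ$ given by the form
$$\sum_{H\in\cA}\vhi(z_H)\,\frac{d\alpha_H}{\alpha_H}.$$
If $V'\subset H$ is a subspace of codimension two in $V$, then
$\sum_{H'\supset V'}z_{H'}$ commutes with $N_H$, and hence with $z_H$. So the
connection is flat. Its monodromy is a representation of $B(\Delta)$ which depends
holomorphically on $z$ and equals $\vhi$ at $z=0$. For general $z$, no two
eigenvalues of a residue differ by a non-zero integer. The restriction to $B_H$ is
then a sum of representations $\xi(h)c_{H,\xi}^{\,x}$. So the monodromy factors
through $\bH(\Delta)$.

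The trace of an element of $B(\Delta)$ is thus an entire function of $z$ which, by
(a), is integral over $\cO$. It has only finitely many translates under the
integer lattice. So it is a holomorphic function of polynomial growth on a finite
cover of the torus of parameters, that is, an element of $\cO$. The characters
$\vhi_c$ obtained in this way are irreducible and distinct, because their
specialisations $\vhi$ are. By (a) there are no others.

Part (c) is Tits' deformation theorem \cite[Thm.~7.4.6]{GP}, since
$\bar K\otimes A$ is semisimple.
\end{proof}

Since $\vhi_c$ is determined by its specialisation $\vhi$, the map
$\vhi\mapsto\vhi_c$ commutes with restriction to $N$, with $\tN\times\cG$, and with
multiplication by linear characters of $\Delta/N$. Taking for $\Delta$ a central
extension, we can also deform a projective representation $\cP'$ of $\tN_\vhi$
associated with $\vhi$ whose factor set has finite order. The result $\cP'_c$ has
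the same factor set and, by the monodromy construction, the same scalars on
$C_\tX(X)$.

The next lemma shows that the choice of $\ell$-power roots in $s$ is harmless.

\begin{lem}   \label{lem:kummer}
 If $\vhi\in\Irr_{\ell'}(N)$, then $\mathfrak K$ fixes $\vhi_c$.
\end{lem}

\begin{proof}
We use the notation of the previous proof. Write
$\vhi=\Ind_{N_\psi}^N(\hat\psi\eta)$ with $\eta\in\Irr_{\ell'}(W_\psi)$. The
deformation applies in the same way to the groups between $W^0$ and $W_\psi$ and
to their projective representations, and $\vhi_c=\Ind(\hat\psi\eta_c)$. Let
$\eta^0$ be an irreducible constituent of the restriction of $\eta$ to $W^0$. Its
degree is prime to $\ell$. By (R) and \eqref{eq:wind}, the values of $\eta^0_c$
involve only roots of the parameters of order prime to $\ell$. So $\mathfrak K$
fixes $\eta_c^0$.

Let $W'$ be the stabiliser of $\eta^0$ in $W_\psi$. Let $\cQ$ be a projective
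representation of $W'$ associated with $\eta^0$, with factor set of finite order.
Then $\eta=\Ind(\cQ\otimes\cQ')$ for a projective representation $\cQ'$ of
$W'/W^0$, and $\eta_c=\Ind(\cQ_c\otimes\cQ')$. For $\kappa\in\mathfrak K$, the
representation $\kappa(\cQ_c)$ is similar to $\la_\kappa\cQ_c$ for a linear
character $\la_\kappa$ of $W'/W^0$. The map $\kappa\mapsto\la_\kappa$ is a
continuous homomorphism, so $\la_\kappa$ has $\ell$-power order.

The determinant of $\cQ_c$ is the monodromy of the determinant connection. It is
therefore $\det\cQ$ times a monomial whose exponents are integral combinations of
the numbers \eqref{eq:wind}. So it is fixed by $\kappa$. Thus
$\la_\kappa^{\eta^0(1)}=1$, and $\la_\kappa=1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Lie}}
We first show that
\begin{equation}   \label{eq:cong}
 \chi(1)\equiv{}^*R_\bL^\bG(\chi)(1)\pmod\ell
\end{equation}
for every character $\chi$ of $X$. We argue by induction on the dimension, for all
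$F$-stable connected reductive groups between $\bL$ and $\bG$. If $\bG\ne\bL$,
Lemma~\ref{lem:sylow}(a) gives an element $z\in Z$ with
$\bG_1=C_\bG^\circ(z)<\bG$. Let $\chi_1$ be the restriction of $\chi$ to $\bG_1^F$.
By the character formula \cite[Prop.~12.2]{DM91} we have
${}^*R_\bL^\bG(\chi)(z)={}^*R_\bL^{\bG_1}(\chi_1)(z)$. The values of a virtual
character at $z$ and at $1$ are congruent modulo $\mathfrak m$, so
\eqref{eq:cong} follows.

The virtual cohomology of $Y$ affords $R_\bL^\bG$. Indeed, for $e\ge2$ we can take
a gallery of length one, and for $e=1$ the group $\bL$ is a torus. By
Theorem~\ref{thm:End}, $\Psi$ is a bijection from $\Irr(\bar K\otimes A)$ onto the
set of constituents of $\bar K\otimes M$, and each constituent occurs in a single
cohomological degree. So $\Psi(\rho)(1)\equiv\pm\rho(1)\pmod\ell$ by
\eqref{eq:cong}. A character of $X$ which does not occur has degree divisible by
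$\ell$. By Proposition~\ref{prop:KZ}(c),
$$\Irr_{\ell'}(N)\to\Irr_{\ell'}(X),\qquad\vhi\mapsto\chi=\Psi(s(\vhi_c)),$$
is therefore a bijection with $\chi(1)\equiv\pm\vhi(1)\pmod\ell$. It commutes with
$\tN$. It commutes with $\cG$ by \eqref{eq:kummer} and Lemma~\ref{lem:kummer}.

It remains to check (1)--(3) of Definition~\ref{def:ind}. By
Lemma~\ref{lem:sylow}(e), $\det\vhi$ has order prime to $\ell$. So we can choose
$\cP'$ such that the values of $\det\cP'$ are $\ell'$-roots of unity. Taking
determinants and using $\ell\nmid\vhi(1)$, we see that the same is true of its
factor set $\alpha$, of its scalars on $C_\tX(X)$, and of all the $\mu_a'$.

Put $\cP_0=\Psi(s(\cP_c'))$. This projective representation of $\tX_\chi$ is
associated with $\chi$, and it has factor set $\alpha$ and the same scalars on
$C_\tX(X)$ as $\cP'$. As $X$ is perfect, the $\ell$-part of $\det\cP_0$ is a linear
character of $\tX_\chi/XC_\tX(X)$. So there is a linear character $\la$ of this
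quotient, of $\ell$-power order, such that the determinant of $\cP=\la\cP_0$ has
$\ell'$-roots of unity as values. Then (1) and (2) hold, and the values of the
$\mu_a$ are $\ell'$-roots of unity.

Let $a=(h,\sigma)\in(\tN\times\cG)_\vhi$. By Proposition~\ref{prop:KZ}(b),
$(\cP_c')^a$ is similar to $\mu_a'\cP_c'$. With $\kappa$ as in \eqref{eq:kummer}, it
follows that $s(\cP_c')^a$ is similar to $\mu_a'\,s(\kappa(\cP_c'))$. By
Lemma~\ref{lem:kummer}, $\kappa(\cP_c')$ is similar to the product of $\cP_c'$ with
a linear character of $\tN_\vhi/N$. As in the proof of that lemma, this character
has $\ell$-power order. Applying $\Psi$, we find that the values of $\mu_a/\mu_a'$
have $\ell$-power order. They also have order prime to $\ell$. So $\mu_a=\mu_a'$,
which is (3). \qed

\section{The McKay--Navarro conjecture}   \label{sec:proof}

We now treat the remaining simple groups.

\subsection{Sylow subgroups of prime order}

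\begin{prop}   \label{prop:cyclic}
 Let $X$ be quasi-simple with a Sylow subgroup $R$ of order $\ell$, and suppose
 that $\ell\nmid|\Out(X)|$. Then $(X,N_X(R))$ satisfies the inductive condition.
\end{prop}

\begin{proof}
Put $N=N_X(R)$. The group $X\rtimes\Gamma$ acts on $\ZZ_\ell X$ by
$(x,h)g=x\,h(g)$. The image of $X\times N$ in this group is a normal subgroup of
index $|\Out(X)|$, and it acts by left and right multiplication. Let $M_0$ be the
non-projective part of $\ZZ_\ell X$ and let $P\to M_0$ be a projective cover. Since
the index is prime to $\ell$, both constructions commute with restriction to
$X\times N$. They also commute with extension of scalars.

Over a large enough ring, $M_0$ is the sum of bimodules $M_b$, one for each block
$b$ of defect one, and $M_b$ induces a stable equivalence between $b$ and its Brauer
correspondent. We recall Rouquier's theorem \cite{Ro98}. The projective cover of
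$M_b$ has one indecomposable summand for each edge of the Brauer tree. There is a
set of edges, determined by $M_b$ and the exceptional vertex, such that the
corresponding summand $P_b'$ gives a tilting complex $P_b'\to M_b$. If the
exceptional multiplicity is one, any vertex may serve as the exceptional vertex.

The stabiliser of $b$ in $\Gamma\times\cG$ acts on the tree. It preserves the
bipartition. Indeed, the lattices obtained through $M_b$ from the irreducible
lattices of $N/R$ belong to the vertices of one of the two classes. A group acting
on a finite tree and preserving the bipartition fixes a vertex. So we may choose the
exceptional vertices equivariantly. Then the sum of the $P_b'$ can be taken to come
from a direct summand $P'$ of $P$ over $\ZZ_\ell[X\rtimes\Gamma]$.

Let $M$ be the total cohomology of $K\otimes(P'\to M_0)$, and take $\tB=\tN$ in
Section~\ref{subsec:ind}. Then $\Psi$ is an equivariant bijection from
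$\Irr(N)=\Irr_{\ell'}(N)$ to $\Irr_{\ell'}(X)$, and $\cP=\Psi(\cP')$ satisfies
(1)--(3).
\end{proof}

\subsection{Alternating groups}
Here the condition comes down to a computation of square classes in $K$. For the
conjecture itself, such computations were made by Brunat and Nath \cite{BN}. We
refer to \cite{Ol} for cores and quotients, and to \cite{HH} for spin characters.

\begin{prop}   \label{prop:alt}
 If $n\ge8$ and $n>\ell$, then $\fA_n$ satisfies the inductive condition.
\end{prop}

\begin{proof}
Let $m$ be the largest power of $\ell$ with $m<n$, and write $n=am+r$ with
$0\le r<m$. Then either $a<\ell$, or $a=\ell$ and $r=0$. Let $\tX$ be the double
cover of $\fS_n$ in which transpositions lift to elements of order four, and let $X$
be its derived subgroup. Let $\tN$ be the preimage of $(\fS_m\wr\fS_a)\times\fS_r$,
and put $N=X\cap\tN$. Then $\tN$ is a proper subgroup containing a Sylow normaliser.

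Let $\cS$ be a $\ZZ/2$-graded central simple $K$-algebra with non-zero odd part. The
centraliser of its even part is $K\oplus Kz$, where $z$ is homogeneous and
$z^2=\delta\in K^\times$. Let $[\cS]$ be the pair formed by the parity of $z$ and
the square class of $\delta$. We put $[\cS]=(0,1)$ if the odd part is zero. This
invariant is preserved by graded Morita equivalence. It is multiplicative on graded
tensor products, for the group law
$(i,\delta)(j,\delta')=(i+j,(-1)^{ij}\delta\delta')$, see \cite[Ch.~IV]{Lam}. Write
$\langle\delta\rangle=(1,\delta)$, so that
$\langle\delta\rangle\langle-\delta\rangle$ is trivial.

Grade $K\tX$ by the sign, and consider a graded simple factor which is central over
$K$. If its invariant is $(1,\delta)$, it corresponds to one $\cG$-stable character
of $X$, and $\cG$ permutes the two extensions to $\tX$ as it permutes
$\pm\sqrt\delta$. If its invariant is $(0,\delta)$, it corresponds to two
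$\tX$-conjugate characters of $X$, which $\cG$ permutes as it permutes
$\pm\sqrt\delta$. The same holds for $\tN$. So it suffices to show that the factors
of $\ell'$-degree of $K\tX$ and of $K\tN$ are central over $K$, and to match them in
a way that preserves the invariants and the action of $Z(X)$.

\smallskip\noindent
\emph{Characters trivial on $Z(X)$.} These are rational for both groups. The
characters of $\ell'$-degree of $\fS_m$ are labelled by the $m$ hooks. Taking the
$m$-quotient and the $m$-core $\mu$ of a partition $\la$ gives a bijection from
$\Irr_{\ell'}(\fS_n)$ to $\Irr_{\ell'}((\fS_m\wr\fS_a)\times\fS_r)$ which commutes
with multiplication by $\sgn$. A character which is not fixed by $\sgn$ has
invariant $\langle1\rangle$. One which is fixed has invariant $(0,j^2)$, where $j$
is a rational intertwiner between the representation and its twist by $\sgn$.

For self-conjugate $\la$, the character values of $\fA_n$ give
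$$j^2=d(\la):=\prod_hh^*,\qquad h^*=(-1)^{(h-1)/2}h,$$
where $h$ runs over the diagonal hook lengths. Let $\la^0$ be the middle component
of the quotient, and write $a=|\la^0|+2b$. The diagonal hook lengths divisible by $m$
are $m$ times those of $\la^0$. The others arise from those of $\mu$ by $b$ moves.
Each move replaces some $h$ by $h+2m$, or inserts a pair $h,2m-h$, where $m\nmid h$.
The elements of $1+\ell\ZZ_\ell$ are squares, so each move multiplies the square
class by $-1$. Hence, modulo squares,
$$d(\la)=(-1)^b\,(m^*)^{|\la^0|}\,d(\la^0)\,d(\mu).$$
The local character has the same invariant. Its intertwiner is the product of those
for $\mu$, for $\la^0$ and for $|\la^0|$ copies of the self-conjugate hook of $\fS_m$,
and of an involution which exchanges the factors belonging to conjugate hooks. This
involution exchanges two sets of $bm$ letters, so it contributes its sign $(-1)^b$
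to $j^2$.

\smallskip\noindent
\emph{Spin characters.} Let $\Cl(\gamma)=K[c]/(c^2-\gamma)$ with $c$ odd, and let
$\cY_n(\gamma)=\Cl(\gamma)\wr\fS_n$ be the Sergeev algebra. For $\gamma=1/2$, the
elements $(i,i+1)(c_i-c_{i+1})$ identify it with the graded tensor product of the
faithful part of $K\tX$ and $\Cl(\gamma)^{\otimes n}$. The subalgebra corresponding
to $\tN$ is $(\cY_m(\gamma)\wr\fS_a)\otimes\cY_r(\gamma)$. So we may compare the
factors of these two algebras.

Let $\la$ be a strict partition of $n$ with $l$ parts. By Schur's character values
\cite[Thm.~8.7]{HH}, the corresponding factor of $K\tX$ is central, with parity
$n-l$ and
$$\delta=(-1)^{\lceil(n-l)/2\rceil}\,2^{n-l}\,\la_1\cdots\la_l.$$
Equivalently, the factor $\la$ of $\cY_n(\gamma)$ has invariant
\begin{equation}   \label{eq:spin}
 \langle\gamma\la_1\rangle\cdots\langle\gamma\la_l\rangle.
\end{equation}
Rescaling the odd part shows that this holds for every $\gamma\in K^\times$.

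The factors of $\ell'$-degree of $\cY_m(\gamma)$ are $(m)$, with invariant
$\langle\gamma m\rangle$, and $(m-i,i)$ for $1\le i\le(m-1)/2$, with trivial
invariant. Up to graded Morita equivalence and trivially graded central simple
factors, they are $\Cl(\gamma m)$ and $K$. The symmetric group acts on a tensor power
of a trivially graded central simple algebra through units of that tensor power, so
such factors do not affect the invariants of a wreath product. Hence the local
factors of $\ell'$-degree are central. They are labelled by a strict partition
$\la^0$ and $(m-1)/2$ ordinary partitions, of total size $a$, together with a strict
partition $\mu$ of $r$. By \eqref{eq:spin} the invariant of such a factor is
$$\prod_i\langle\gamma m\la_i^0\rangle\prod_i\langle\gamma\mu_i\rangle.$$

Taking the $m$-bar quotient and the $m$-bar core is a bijection from the labels $\la$
of $\ell'$-degree onto the local labels of $\ell'$-degree. The parts of $\la$
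divisible by $m$ are the $m\la_i^0$. The other parts arise from those of $\mu$ by
moves which replace a part $i$ by $i+m$, or insert a pair $i,m-i$, where $m\nmid i$.
Neither move changes \eqref{eq:spin}. So the invariants agree.
\end{proof}

\subsection{Proof of (MNC)}

\begin{proof}[Proof of Theorem~\ref{thm:ind}]
We use the classification of the finite simple groups. Suppose first that $S$ is a
sporadic group, the Tits group, a group of Lie type with exceptional multiplier, or
$\fA_n$ with $n\le\max(7,\ell)$. Then the Schur multiplier and the outer automorphism
group of $S$ are $\{2,3\}$-groups. Outside the exceptions of the theorem we have
$\ell^2\nmid|S|$, so Proposition~\ref{prop:cyclic} applies. The other alternating
groups are covered by Proposition~\ref{prop:alt}.

Now let $S$ be any other group of Lie type. If $\ell$ is the defining characteristic,
the condition holds by \cite{Ru,Jo1}. If $S$ is a Suzuki or Ree group, it holds by
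\cite{Jo2}. In all remaining cases the universal covering group of $S$ is a group
$\bG^F$ as in Theorem~\ref{thm:Lie}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\ell\ge17$, then $\ell^2$ does not divide the order of any sporadic group, of the
Tits group, or of any group of Lie type with exceptional multiplier \cite{Atl}. So by
Theorem~\ref{thm:ind} every non-abelian simple group of order divisible by $\ell$
satisfies the inductive condition. Now (MNC) follows from \cite[Thm.~A]{NSV}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDR} C. Bonnaf\'e, J.-F. Dat, R. Rouquier, Derived categories and
Deligne--Lusztig varieties II. \emph{Ann. of Math.} {\bf185} (2017).

\bibitem{BMa92} M. Brou\'e, G. Malle, Th\'eor\`emes de Sylow g\'en\'eriques pour les
groupes r\'eductifs sur les corps finis. \emph{Math. Ann.} {\bf292} (1992).

\bibitem{BMa93} M. Brou\'e, G. Malle, Zyklotomische Heckealgebren.
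\emph{Ast\'erisque} {\bf212} (1993).

\bibitem{BMM} M. Brou\'e, G. Malle, J. Michel, Generic blocks of finite reductive
groups. \emph{Ast\'erisque} {\bf212} (1993).

\bibitem{BMR} M. Brou\'e, G. Malle, R. Rouquier, Complex reflection groups, braid
groups, Hecke algebras. \emph{J. reine angew. Math.} {\bf500} (1998).

\bibitem{BMi} M. Brou\'e, J. Michel, Sur certains \'el\'ements r\'eguliers des groupes
de Weyl et les vari\'et\'es de Deligne--Lusztig associ\'ees. In: \emph{Finite Reductive
Groups}, Progr. Math. 141, Birkh\"auser, 1997.

\bibitem{BN} O. Brunat, R. Nath, The Navarro conjecture for the alternating groups.
\emph{Algebra Number Theory} {\bf15} (2021).

\bibitem{CS} M. Cabanes, B. Sp\"ath, The McKay conjecture on character degrees.
\emph{Ann. of Math.}, arXiv:2410.20392.

\bibitem{Atl} J. H. Conway, R. T. Curtis, S. P. Norton, R. A. Parker, R. A. Wilson,
\emph{Atlas of Finite Groups}. Clarendon Press, 1985.

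\bibitem{Co1} S. Cotner, Modular functoriality for finite groups. arXiv:2609.17060.

\bibitem{Co2} S. Cotner, Base change and the Mackey formula in Deligne--Lusztig
theory. arXiv:2609.22331.

\bibitem{DL} P. Deligne, G. Lusztig, Representations of reductive groups over finite
fields. \emph{Ann. of Math.} {\bf103} (1976).

\bibitem{DM91} F. Digne, J. Michel, \emph{Representations of Finite Groups of Lie
Type}. Cambridge University Press, 1991.

\bibitem{DM14} F. Digne, J. Michel, Parabolic Deligne--Lusztig varieties.
\emph{Adv. Math.} {\bf257} (2014).

\bibitem{Ete24} A. Eteve, Free monodromic Hecke categories and their categorical
traces. arXiv:2412.13323.

\bibitem{Ete26} A. Eteve, On the Brou\'e--Digne--Michel conjectures: disjointness of
the cohomology groups. arXiv:2611.16017.

\bibitem{Eti} P. Etingof, Proof of the Brou\'e--Malle--Rouquier conjecture in
characteristic zero (after I.~Losev and I.~Marin--G.~Pfeiffer). \emph{Arnold Math. J.}
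{\bf3} (2017).

\bibitem{GP} M. Geck, G. Pfeiffer, \emph{Characters of Finite Coxeter Groups and
Iwahori--Hecke Algebras}. Oxford University Press, 2000.

\bibitem{GLS} D. Gorenstein, R. Lyons, R. Solomon, \emph{The Classification of the
Finite Simple Groups, Number 3}. American Mathematical Society, 1998.

\bibitem{HN} X. He, S. Nie, Minimal length elements of finite Coxeter groups.
\emph{Duke Math. J.} {\bf161} (2012).

\bibitem{HH} P. N. Hoffman, J. F. Humphreys, \emph{Projective Representations of the
Symmetric Groups}. Oxford University Press, 1992.

\bibitem{Jo1} B. Johansson, On the inductive McKay--Navarro condition for finite
groups of Lie type in their defining characteristic. \emph{J. Algebra} (2022).

\bibitem{Jo2} B. Johansson, The inductive McKay--Navarro condition for the Suzuki and
Ree groups. arXiv, 2021.

\bibitem{KM} R. Kessar, G. Malle, Quasi-isolated blocks and Brauer's height zero
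conjecture. \emph{Ann. of Math.} {\bf178} (2013).

\bibitem{Lam} T. Y. Lam, \emph{Introduction to Quadratic Forms over Fields}. American
Mathematical Society, 2005.

\bibitem{LS} G. I. Lehrer, T. A. Springer, Reflection subquotients of unitary
reflection groups. \emph{Canad. J. Math.} {\bf51} (1999).

\bibitem{LY} G. Lusztig, Z. Yun, Endoscopy for Hecke categories, character sheaves and
representations. \emph{Forum Math. Pi} {\bf8} (2020).

\bibitem{Ma99} G. Malle, On the rationality and fake degrees of characters of
cyclotomic algebras. \emph{J. Math. Sci. Univ. Tokyo} {\bf6} (1999).

\bibitem{Ma07} G. Malle, Height 0 characters of finite groups of Lie type.
\emph{Represent. Theory} {\bf11} (2007).

\bibitem{Na} G. Navarro, The McKay conjecture and Galois automorphisms.
\emph{Ann. of Math.} {\bf160} (2004).

\bibitem{NSV} G. Navarro, B. Sp\"ath, C. Vallejo, A reduction theorem for the
Galois--McKay conjecture. \emph{Trans. Amer. Math. Soc.} {\bf373} (2020).

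\bibitem{Ol} J. B. Olsson, \emph{Combinatorics and Representations of Finite Groups}.
Universit\"at Essen, 1993.

\bibitem{Ri} J. Rickard, Finite group actions and \'etale cohomology.
\emph{Publ. Math. IH\'ES} {\bf80} (1994).

\bibitem{Ro98} R. Rouquier, The derived category of blocks with cyclic defect groups.
In: \emph{Derived Equivalences for Group Rings}, Lecture Notes in Math. 1685, Springer,
1998.

\bibitem{Ro02} R. Rouquier, Complexes de cha\^\i nes \'etales et courbes de
Deligne--Lusztig. \emph{J. Algebra} {\bf257} (2002).

\bibitem{Ru} L. Ruhstorfer, The Navarro refinement of the McKay conjecture for finite
groups of Lie type in defining characteristic. \emph{J. Algebra} {\bf582} (2021).

\bibitem{RS} L. Ruhstorfer, A. A. Schaeffer Fry, The McKay--Navarro conjecture for the
prime 2. \emph{Adv. Math.} (2025).

\bibitem{RSST} L. Ruhstorfer, A. A. Schaeffer Fry, B. Sp\"ath, J. Taylor, Towards the
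inductive McKay--Navarro condition for groups of Lie type. arXiv, 2025.

\bibitem{Sp09} B. Sp\"ath, The McKay conjecture for exceptional groups and odd primes.
\emph{Math. Z.} {\bf261} (2009).

\bibitem{Sp10} B. Sp\"ath, Sylow $d$-tori of classical groups and the McKay
conjecture, I and II. \emph{J. Algebra} {\bf323} (2010).

\bibitem{TV} D. Treumann, A. Venkatesh, Functoriality, Smith theory, and the Brauer
homomorphism. \emph{Ann. of Math.} {\bf183} (2016).

\end{thebibliography}

\end{document}
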